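\documentclass[12pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,enumitem}
\allowdisplaybreaks
\setlist[itemize]{label={$\bullet$}, leftmargin=36pt, itemsep=3pt}

\let\pa\partial
\let\na\nabla
\let\eps\varepsilon
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\diver}{\operatorname{div}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\avv}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\sA}{{\mathsf A}}
\newcommand{\sB}{{\mathsf B}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}

\begin{document}

\title[Optimal rate in the Navier--Stokes--Fourier limit]{Optimal rate in the Navier--Stokes--Fourier limit \\ for renormalized solutions \\ of the Boltzmann equation}
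\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
An error estimate of optimal order is proved for the incompressible Navier--Stokes--Fourier limit of the Boltzmann equation on the torus with hard cutoff potentials. It holds for every DiPerna--Lions solution as long as the fluid solution is smooth, and it is uniform in time for decaying flows. The fluid solution may be large, and no local conservation law or bound beyond the entropy inequality is assumed for the kinetic solution. For ill-prepared data, the same rate is obtained once the nonlinear sound waves are included. Convergence also holds after a kinetic initial layer. The proof uses a {\em glued entropy}, which joins the entropy relative to the fluid state to the entropy relative to equilibrium. The errors caused by the gluing are absorbed into the dissipation by interpolation.
\end{abstract}

\maketitle

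\section{Introduction}

The Boltzmann equation describes a dilute gas on the scale of the mean free path. When the Knudsen and Mach numbers are small and comparable, the gas is expected to follow the incompressible Navier--Stokes--Fourier equations. For general data, the available global solutions are the renormalized solutions of DiPerna and Lions \cite{DiLi89}. They are not known to conserve momentum and energy locally, and a recent preprint shows that they need not be unique \cite{Ope26}. Nevertheless, they converge to Leray solutions of the fluid equations. This was the aim of the program of Bardos, Golse, and Levermore \cite{BGL93}, achieved by Golse and Saint-Raymond \cite{GoSa04,GoSa09}. The proof uses compactness and gives no bound for the error. The natural tool for such a bound is the relative entropy method. In the Navier--Stokes regime, however, it has required properties that renormalized solutions are not known to have.

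In this paper, we remove these requirements and obtain the optimal convergence rate for all renormalized solutions. Our starting point is an idea of Geltner, Heitzinger, and J\"ungel \cite{GHJ26} for cross-diffusion systems: one modifies the entropy in the range where the relative entropy computation breaks down, and absorbs the remainders into the dissipation.

\subsection{Model equations and definitions}

The particle density $F(t,x,v)\ge0$ solves
\begin{align}\label{1.eq}
  \eps\pa_tF+v\cdot\na_xF=\frac1\eps\int_{\R^3}\int_{{\mathbb S}^2}
  (F'F_*'-FF_*)B\,d\sigma dv_*,\quad F(0)=F_\eps^0,
\end{align}
for $x\in\T^3=\R^3/{\mathbb Z}^3$, $v\in\R^3$, and $t>0$. Here $B=B(v-v_*,\sigma)$ is the collision kernel, and $F_*$, $F'$, $F'_*$ are the values of $F$ at
\begin{align*}
  v_*,\quad v'=\tfrac12(v+v_*+|v-v_*|\sigma),\quad v_*'=\tfrac12(v+v_*-|v-v_*|\sigma).
\end{align*}
Let $M=(2\pi)^{-3/2}e^{-|v|^2/2}$ and $d\mu=BMM_*d\sigma dv_*dv$. The measure $\mu$ is invariant under the exchange of the two particles and under the exchange of primed and unprimed velocities. We write
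\begin{align*}
  \av{\phi}=\int_{\R^3}\phi Mdv,\quad \|\phi\|=\av{\phi^2}^{1/2},\quad
  \avv{\Xi}=\int\Xi\,d\mu,\quad [\phi]=\phi'+\phi_*'-\phi-\phi_*.
\end{align*}
For $z=F/M$, equation \eqref{1.eq} becomes $\cT z=\eps^{-2}\cQ(z)$, where
\begin{align*}
  \cT=\pa_t+\eps^{-1}v\cdot\na_x,\quad
  \cQ(z)=\iint(z'z_*'-zz_*)BM_*d\sigma dv_*.
\end{align*}
With $h(z|Z)=z\log(z/Z)-z+Z$, the relative entropy and the entropy production are
\begin{align*}
  H(F|G)=\int_{\T^3}\int_{\R^3}h(F|G)dvdx,\quad
  D(z)=\frac14\Big\langle\!\!\Big\langle(z'z_*'-zz_*)\log\frac{z'z_*'}{zz_*}\Big\rangle\!\!\Big\rangle.
\end{align*}

The linearized operator is $L\phi=-\iint[\phi]BM_*d\sigma dv_*$. Its kernel consists of the functions $\rho+u\cdot v+\frac12\theta(|v|^2-3)$, which we identify with the triples $V=(\rho,u,\theta)$. We denote by $\Pi$ the orthogonal projection of $L^2(Mdv)$ onto $\ker L$ and set $\phi^\perp=\phi-\Pi\phi$. Let
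\begin{align*}
  \sA=v\otimes v-\tfrac13|v|^2I,\quad \sB=\tfrac12(|v|^2-5)v,
\end{align*}
and let $\widehat\sA$, $\widehat\sB$ be the solutions to $L\widehat\sA=\sA$, $L\widehat\sB=\sB$ that are orthogonal to $\ker L$. The viscosity and heat conductivity are $\nu=\frac1{10}\av{\sA:\widehat\sA}$ and $\kappa=\frac2{15}\av{\sB\cdot\widehat\sB}$. The incompressible Navier--Stokes--Fourier equations read
\begin{align}\label{1.nsf}
  \pa_tu+u\cdot\na u+\na\pi=\nu\Delta u,\quad \diver u=0,\quad
  \pa_t\theta+u\cdot\na\theta=\kappa\Delta\theta.
\end{align}

General data also generate sound waves, which do not disperse on the torus. To describe them, set $\Sigma(u)=\na u+\na u^T-\frac23(\diver u)I$ and
\begin{align*}
  \cA V&=\big(\diver u,\ \na(\rho+\theta),\ \tfrac23\diver u\big),\\
  \cG(V)&=\big(0,\ \nu\diver\Sigma(u)-\Sigma(u)u-\tfrac52\theta\na\theta,\
  \tfrac53(\kappa\Delta\theta-u\cdot\na\theta)\big).
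\end{align*}
The equation $\pa_tV+\eps^{-1}\cA V=\cG(V)$ is the weakly nonlinear form of the compressible Navier--Stokes--Fourier system in entropy variables. The acoustic operator $\cA$ is skew-adjoint, and averaging along its group leads to
\begin{align}\label{1.avg}
  \pa_tW=\overline\cG(W):=\lim_{s_0\to\infty}\frac1{s_0}\int_0^{s_0}\cG_s(W)ds,
  \quad \cG_s(W)=e^{s\cA}\cG(e^{-s\cA}W).
\end{align}
This is the weakly compressible Navier--Stokes system; see \cite{JiLe11} and, for the isentropic case, \cite{Mas01}. If $(u,\theta)$ solves \eqref{1.nsf}, then $W=(-\theta,u,\theta)$ solves \eqref{1.avg}, as we check in Section \ref{sec.end}.

The convergence of renormalized solutions to \eqref{1.nsf} was proved in \cite{GoSa04,GoSa09,LeMa10}, after conditional results in \cite{BGL93,LiMa01}. It is weak in general, and strong for well-prepared data when the limit satisfies the energy equality. Stronger convergence results, including error bounds, are available for solutions constructed by perturbation methods \cite{BaUk91,Bri15,DEL89,GaTr20,Guo06}. These require the data to be close to a Maxwellian in a strong norm.

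Yau's relative entropy method \cite{Yau91} was applied to the Navier--Stokes limit in \cite{GLS00} under additional hypotheses on the solutions. In the incompressible Euler regime, Saint-Raymond obtained an unconditional result for well-prepared data without temperature fluctuations \cite{Sai03}. She treated sound waves and initial layers under an extra a priori bound \cite{Sai09}. The closest method to ours is the renormalized relative entropy of Ars\'enio and Saint-Raymond \cite{ArSa19}, which they combine with compactness arguments to study limits of the Vlasov--Maxwell--Boltzmann system. To our knowledge, no convergence rate towards \eqref{1.nsf} or \eqref{1.avg} was known for general renormalized solutions. We prove the following:
\begin{itemize}
\item Every renormalized solution satisfies a relative entropy estimate whose constant is independent of $\eps$ and whose remainder has the optimal order.
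\item The estimate includes temperature fluctuations and sound waves of arbitrary size on the scale $\eps$, and it can hold on the whole time axis.
\end{itemize}

We use the following solution concepts.

\begin{definition}[Renormalized solution]\label{def.ren}
A nonnegative function $F\in C^0([0,\infty);L^1(\T^3\times\R^3))$ with $F(0)=F_\eps^0$ is a {\em renormalized solution} to \eqref{1.eq} if $z=F/M$ satisfies
\begin{align}\label{1.ei}
  H(F(t)|M)+\eps^{-2}\int_0^t\int_{\T^3}D(z)dxds\le H(F_\eps^0|M)
  \quad\mbox{for all }t>0,
\end{align}
and if $\cT\beta(z)=\eps^{-2}\beta'(z)\cQ(z)$ holds in the sense of distributions for all $\beta\in C^1([0,\infty))$ such that $\beta'$ has compact support.
\end{definition}

Such solutions exist under Assumptions (A1)--(A2) below \cite{BGL93,DiLi89,DiLi91}.

\begin{definition}[Strong solution]\label{def.str}
Let $0<T\le\infty$. A smooth solution $W$ to \eqref{1.avg} on $[0,T)\times\T^3$ is a {\em strong solution} if
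\begin{align*}
  K:=\sup_{0\le t<T}\|W(t)\|_{H^{12}(\T^3)}+\int_0^T\|W(t)\|_{H^{12}(\T^3)}dt<\infty.
\end{align*}
A smooth solution $(u,\theta)$ to \eqref{1.nsf} is strong if $W=(-\theta,u,\theta)$ satisfies this bound.
\end{definition}

System \eqref{1.avg} is semilinear and uniformly parabolic \cite{JiLe11}, so smooth data give a strong solution for short times. Large solutions with $T=\infty$ are listed in Section \ref{sec.ex}. We have not optimized the Sobolev index.

\subsection{Main results}

Our assumptions are:
\begin{itemize}
\item[(A1)] Kernel: $B=|v-v_*|^\gamma b(\sigma\cdot(v-v_*)/|v-v_*|)$, where $0\le\gamma\le1$ and $b$ is measurable and bounded above and below by positive constants.
\item[(A2)] Initial data: $F_\eps^0\ge0$ and $H(F_\eps^0|M)<\infty$.
\end{itemize}
Hard spheres correspond to $\gamma=1$ and constant $b$. We distinguish three classes of data; see Table \ref{table}.

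\subsection*{Well-prepared data}

Given a strong solution to \eqref{1.nsf}, let $V=u\cdot v+\frac12\theta(|v|^2-5)$ and $M_\eps=Me^{\eps V}$. This is a local Maxwellian whose density, velocity, and temperature are $1-\eps\theta$, $\eps u$, and $1+\eps\theta$, up to terms of order $\eps^2$.

\begin{theorem}[Navier--Stokes--Fourier limit I]\label{thm.1}
Assume (A1)--(A2), and let $(u,\theta)$ be a strong solution to \eqref{1.nsf}. There exist $\eps_0,C>0$, depending only on $B$ and $K$, such that every renormalized solution $F_\eps$ to \eqref{1.eq} with $\eps\le\eps_0$ satisfies
\begin{align}\label{1.main}
  \sup_{0\le t<T}\frac1{\eps^2}H(F_\eps(t)|M_\eps(t))
  \le C\Big(\frac1{\eps^2}H(F_\eps^0|M_\eps(0))+\eps^2\Big).
\end{align}
If $H(F_\eps^0|M_\eps(0))\le C_0\eps^4$, then, with $C$ depending also on $C_0$,
\begin{align}\label{1.L1}
  \sup_{0\le t<T}\int_{\T^3}\int_{\R^3}(1+|v|^2)
  \Big|\frac{F_\eps-M}{\eps}-MV\Big|dvdx\le C\eps.
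\end{align}
For such data, the order in \eqref{1.main} is optimal: unless $(u,\theta)(0)$ is constant, it holds for every $0<T'<T$ that
\begin{align}\label{1.opt}
  \liminf_{\eps\to0}\frac1{\eps^4}\int_0^{T'}H(F_\eps(t)|M_\eps(t))dt>0.
\end{align}
\end{theorem}

\subsection*{Data with sound waves}

We now drop the constraints $\diver u=0$ and $\rho+\theta=0$. For a strong solution $W$ to \eqref{1.avg}, set
\begin{align}\label{1.Veps}
  V_\eps(t)=e^{-t\cA/\eps}W(t),\quad M_\eps=Me^{\eps V_\eps}.
\end{align}

\begin{theorem}[Navier--Stokes--Fourier limit II]\label{thm.2}
Assume (A1)--(A2), and let $W$ be a strong solution to \eqref{1.avg}. Then the assertions \eqref{1.main} and \eqref{1.L1} of Theorem \ref{thm.1} hold with $M_\eps$ given by \eqref{1.Veps} and $V$ replaced by $V_\eps$.
\end{theorem}

\subsection*{Data with an initial layer}

Finally, we allow initial fluctuations outside $\ker L$. We use the entropic convergence of \cite{BGL93}:
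\begin{itemize}
\item[(A3)] There exists $g^0\in L^2(Mdvdx)$ such that $(F_\eps^0-M)/(\eps M)\rightharpoonup g^0$ weakly in $L^1(Mdvdx)$ and $\eps^{-2}H(F_\eps^0|M)\to\frac12\int_{\T^3}\|g^0\|^2dx$ as $\eps\to0$.
\end{itemize}

\begin{theorem}[Navier--Stokes--Fourier limit III]\label{thm.3}
Assume (A1)--(A3). Let $W$ be a strong solution to \eqref{1.avg} with $W(0)=\Pi g^0$, and define $M_\eps$ by \eqref{1.Veps}. Then every family of renormalized solutions satisfies
\begin{align*}
  \lim_{\eps\to0}\sup_{\tau\le t<T}\frac1{\eps^2}H(F_\eps(t)|M_\eps(t))=0
  \quad\mbox{for all }0<\tau<T.
\end{align*}
\end{theorem}

No regularity of $(g^0)^\perp$ is needed. All three theorems require a smooth fluid solution, and we make no claim about rates towards general Leray solutions.

\begin{table}[ht]
\caption{Summary of the results. The error refers to the fluctuation $(F_\eps-M)/\eps$.}\label{table}
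\begin{tabular}{|l|l|l|c|}
\hline
Initial fluctuation & Limit system & Error & Thm. \\ \hline
Incompressible & \eqref{1.nsf} & $O(\eps)$ & 1 \\
Smooth, with values in $\ker L$ & \eqref{1.avg} & $O(\eps)$ & 2 \\
In $L^2$, with smooth fluid part & \eqref{1.avg} & $o(1)$ for $t>0$ & 3 \\ \hline
\end{tabular}
\end{table}

\subsection{Key ideas of the proofs}

Let $Z=e^\psi$ be an approximate solution to $\cT Z=\eps^{-2}\cQ(Z)$, with $\psi$ of order $\eps$. The usual relative entropy density is
\begin{align*}
  h(z|Z)=h(z|1)-\psi z+Z-1.
\end{align*}
To differentiate the term $\psi z$, one needs the equation without renormalization. Since $\psi$ contains $\eps\theta|v|^2$, one also needs a bound for third moments. Neither is available.

Glued entropies were constructed by Braukhoff, Raithel, and Zamponi \cite{BRZ22} for a regularity problem, and they were brought into the relative entropy method in \cite{GHJ26}. There, the difficulty lies at small densities, where the entropy is replaced by a second, simpler one. Here it lies at large densities, and the second entropy is $h(z|1)$. We use
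\begin{align}\label{1.eta}
  \eta=h(z|1)-\psi\beta(z)+Z-1,
\end{align}
where $\beta(z)=z$ for $z\le2$ and $\beta$ is constant for $z\ge3$. The evolution of $\eta$ follows from Definition \ref{def.ren} alone. A truncation of this type also appears in \cite{ArSa19}. The new point is that all errors caused by the gluing can be estimated pointwise in $(t,x)$ by $E=\av{\eta}$ and a relative dissipation $\cD$. Neither velocity averaging nor equi-integrability is needed.

Collisions whose four velocities satisfy $z\le2$ do not see the gluing. The other collisions produce an error of size $\eps^{-2}\psi^2$, which is of order one in the Navier--Stokes scaling. Because of the velocity weights, this error is bounded by
\begin{align*}
  C(E+m^{3/4}),\quad\mbox{where }m=\av{1_{\{z>2\}}}.
\end{align*}
The obvious bound $m\le CE$ is too weak for Gronwall's lemma. However, a state close to $Z$ with small dissipation can exceed the level $2$ only on a much smaller set. We show that $m\le C(\cD+\eps^2E+E^2)$, and therefore
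\begin{align*}
  m^{3/4}\le\alpha\eps^{-2}\cD+C(\alpha)(E+\eps^6)\quad\mbox{for every }\alpha>0.
\end{align*}
This interpolation takes the place of the Gagliardo--Nirenberg step in \cite{GHJ26}. It yields a stability estimate around a general approximate solution (Theorem \ref{thm.4}). The function $\psi$ is then obtained from a Chapman--Enskog expansion and the filtering method of Schochet \cite{Sch94}.

Section \ref{sec.12} contains the stability estimate and the proofs of Theorems \ref{thm.1} and \ref{thm.2}. The initial layer is treated in Section \ref{sec.3}, and Section \ref{sec.ex} gives examples.

\section{Proof of Theorems \ref{thm.1} and \ref{thm.2}}\label{sec.12}

Throughout, $0<\eps\le1$. For a function $X$ of $v$, we write $X=O(\lambda)$ if $|X|\le\lambda\omega$, where $\omega$ is independent of $(\eps,t,x)$ and belongs to $L^p(Mdv)$ for all $p<\infty$. For functions of $(v,v_*,\sigma)$, we use the same notation with $L^p(\mu)$. Constants may depend on $B$ and on these majorants.

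The collision frequency $\Lambda(v)=\iint BM_*d\sigma dv_*$ satisfies $c\le\Lambda\le C(1+|v|)$. Hence, by H\"older's inequality, the $O$ notation is compatible with products, with evaluation at any of the four velocities, with $\Pi$, and with integration against $BM_*d\sigma dv_*$. If $\Xi=O(1)$, then H\"older's inequality for the measure $MM_*d\sigma dv_*dv$ gives
\begin{align}
  \avv{|\Xi|\phi}&\le C\av{\phi}^{3/4}\quad\mbox{if }0\le\phi(v)\le 4,\label{2.H1}\\
  \avv{|\Xi\phi\phi_*|}&\le C\|\phi\|^2\quad\mbox{if }\phi\in L^2(Mdv).\label{2.H2}
\end{align}
By the symmetries of $\mu$, these bounds also hold for the other velocities. We need two known properties of the linearized operator.

\begin{lemma}\label{lem.L}
The functions $\widehat\sA$ and $\widehat\sB$ belong to $L^p(Mdv)$ for all $p<\infty$. Moreover, with $d\mu_0=\min\{1,|v-v_*|^\gamma\}MM_*d\sigma dv_*dv$,
\begin{align}\label{2.gap}
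  \|\phi^\perp\|^2\le C\int[\phi]^2d\mu_0\quad\mbox{for all }\phi\in L^2(Mdv).
\end{align}
\end{lemma}

\begin{proof}
Inequality \eqref{2.gap} is the spectral gap estimate of \cite{BaMo05}, applied to the kernel $\min\{1,|v-v_*|^\gamma\}$. That result requires only that the kernel be bounded below by a positive constant for large relative velocities.

For the first claim, we recall an interpolation argument; compare \cite{LeMa10}. Write $L=\Lambda(I-\mathcal K)$. The operator $\mathcal K$ is bounded on $L^\infty$, and it is self-adjoint and compact on $L^2(\Lambda Mdv)$ \cite{Gra63}. By interpolation of compactness \cite{Kra60}, it is compact on $L^p(\Lambda Mdv)$ for $2\le p<\infty$. On this space, $I-\mathcal K$ has index zero and kernel $\ker L$. Its range is therefore the set of all $\phi$ with $\Lambda\phi\perp\ker L$. This set contains $\sA/\Lambda$ and $\sB/\Lambda$.
\end{proof}

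\subsection{Construction of the glued entropy}

Fix $\beta\in C^1([0,\infty))$ such that $\beta(z)=z$ on $[0,2]$, $0\le\beta'\le1$, and $\beta'=0$ on $[3,\infty)$. We call a measurable function $\psi(t,x,v)$ {\em admissible} if $|\psi|\le1/10$, if $\psi$ vanishes for large $|v|$, and if $\psi$ is locally Lipschitz continuous in $(t,x)\in[0,T)\times\T^3$, uniformly in $v$. We set $Z=e^\psi$, define $\eta$ by \eqref{1.eta}, and write
\begin{align*}
  y=\sqrt z-\sqrt Z,\quad E=\av{\eta},\quad S=\{v:z>2\},\quad m=\av{1_S}.
\end{align*}

\begin{lemma}\label{lem.eta}
For all $z\ge0$, $Z>0$, and $a\in\R$,
\begin{align}
  (z-Z)a&\le h(z|Z)+Z(e^a-1-a),\label{2.young}\\
  h(z|Ze^a)&\le2h(z|Z)+2Z(\cosh a-1).\label{2.change}
\end{align}
If $Z=e^\psi$ with $|\psi|\le1/10$, then $y\ge1/3$ on $S$ and
\begin{align}\label{2.equiv}
  y^2\le h(z|Z)\le2\eta\le4h(z|Z),\quad |\beta(z)-Z|\le C|y|.
\end{align}
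In particular, $\|y\|^2+m\le CE$.
\end{lemma}

\begin{proof}
The function $z\mapsto za-h(z|Z)$ is maximal at $z=Ze^a$, which gives \eqref{2.young}. Inequality \eqref{2.change} follows from
\begin{align*}
  h(z|Ze^a)=h(z|Z)-(z-Z)a+Z(e^a-1-a)
\end{align*}
and \eqref{2.young} with $-a$ in place of $a$. The bound $y^2\le h(z|Z)$ follows from $\log\sqrt{Z/z}\le\sqrt{Z/z}-1$.

Next, $\eta=h(z|Z)+\psi(z-\beta(z))$. The last term vanishes for $z\le2$. For $z>2$, its modulus is at most $(z-2)/10$, whereas convexity gives $h(z|Z)\ge(z-2)\log(2/Z)\ge(z-2)/2$. This proves the comparison of $\eta$ and $h(z|Z)$.

Finally, $y\ge\sqrt2-e^{1/20}>1/3$ and $|\beta(z)-Z|\le3$ on $S$. Outside $S$, we have $\beta(z)-Z=(\sqrt z+\sqrt Z)y$.
\end{proof}

We abbreviate
\begin{align*}
  p=zz_*,\quad P=ZZ_*,\quad q=\sqrt{p'}-\sqrt p,\quad \bar q=\sqrt{P'}-\sqrt P,
\end{align*}
where $p'=z'z_*'$ and $P'=Z'Z_*'$. The relative dissipation and the residual of $\psi$ are
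\begin{align*}
  \cD=\avv{(q-\bar q)^2},\quad R=\cT\psi-\eps^{-2}Z^{-1}\cQ(Z).
\end{align*}
Recall that $(p'-p)\log(p'/p)\ge4q^2$. Thus $\cD\le2D(z)+C$, and $\cD$ is integrable over $\T^3$ and bounded time intervals.

\begin{lemma}\label{lem.evol}
Let $F$ be a renormalized solution and let $\psi$ be admissible. Then, for $0<t<T$,
\begin{align}\label{2.evol}
  \int_{\T^3}E(t)dx\le\int_{\T^3}E(0)dx+\int_0^t\int_{\T^3}
  \Big(\frac{\avv{J}}{4\eps^2}-\av{(\beta(z)-Z)R}\Big)dxds,
\end{align}
where
\begin{align*}
  J=-(p'-p)\log\frac{p'}{p}+(p'-p)[\psi\beta'(z)]+(P'-P)[\beta(z)/Z].
\end{align*}
\end{lemma}

\begin{proof}
Since $|p'-p|\le q^2+2|q|\sqrt p$ and $\beta'(z)=0$ for $z\ge3$, we have
\begin{align}\label{2.pp}
  |p'-p|\beta'(z)\le q^2+2|q|\sqrt{3z_*}.
\end{align}
Moreover, $\avv{z_*}\le C\av{(1+|v|)z}\le C(1+\av{h(z|1)})$ by \eqref{2.young}. In view of \eqref{1.ei}, the left-hand side of \eqref{2.pp} is integrable with respect to $d\mu dxdt$ on bounded time intervals. The renormalized equation contains no derivatives in $v$, so $\psi M$ can be used as a test function by approximation. This gives
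\begin{align*}
  \int_{\T^3}\av{\psi\beta(z)}dx\Big|_0^t
  =\int_0^t\int_{\T^3}\big(\av{\beta(z)\cT\psi}+\eps^{-2}\av{\psi\beta'(z)\cQ(z)}\big)dxds.
\end{align*}
Also, $\frac{d}{dt}\int_{\T^3}\av{Z}dx=\int_{\T^3}\av{Z\cT\psi}dx$. Together with \eqref{1.ei}, we find that
\begin{align*}
  \int_{\T^3}Edx\Big|_0^t\le-\int_0^t\int_{\T^3}
  \big(\eps^{-2}D(z)+\eps^{-2}\av{\psi\beta'(z)\cQ(z)}+\av{(\beta(z)-Z)\cT\psi}\big)dxds.
\end{align*}
We insert $\cT\psi=R+\eps^{-2}\cQ(Z)/Z$ and use $\av{\cQ(Z)}=0$. The result follows from the symmetrization $\av{\phi\cQ(z)}=-\frac14\avv{(p'-p)[\phi]}$ and its counterpart for $Z$, in which all integrals converge absolutely.
\end{proof}

\subsection{Pointwise estimates}

We fix a point $(t,x)$ at which $E$ and $D(z)$ are finite. The first estimate shows that the gluing preserves the dissipation, up to a controlled error.

\begin{lemma}\label{lem.coll}
Let $0\le\lambda\le1$, $|\psi|\le1/10$, $\psi^2=O(\lambda)$, and $[\psi]=O(\lambda)$. Then there exist $c,C>0$ such that
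\begin{align*}
  \avv{J}\le-c\cD+C\lambda(E+m^{3/4}+\lambda^4).
\end{align*}
\end{lemma}

\begin{proof}
Set $\delta=P'-P=P(e^{[\psi]}-1)$. Then $\delta=O(\lambda)$, $|\delta|\le1$, and $|\bar q|\le|\delta|$. Let $\cB$ be the set of collisions for which at least one of $v,v_*,v',v_*'$ belongs to $S$. This set is invariant under the symmetries of $\mu$.

{\em Step 1: Collisions outside $\cB$.} Here $\beta(z)=z$ and $\beta'(z)=1$ at all four velocities. Set $w=z/Z-1$, $r=p/P$, and $l=\log(r'/r)$. As $D(z)<\infty$, the numbers $r$ and $r'$ are $\mu$-a.e.\ either both positive or both zero; in the latter case, we put $l=0$. Since $[\psi]=\log(P'/P)$ and $r=1+w+w_*+ww_*$,
\begin{align*}
  J=-(P'r'-Pr)l+\delta(r'-r)-\delta(w'w_*'-ww_*).
\end{align*}
The first two terms can be written in two ways:
\begin{align*}
  -(P'r'-Pr)l+\delta(r'-r)&=-P(r'-r)l+\delta(r'-r-r'l)\\
  &=-P'(r'-r)l+\delta(r'-r-rl).
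\end{align*}
We have $rl\le r'-r\le r'l$. Using the first form if $\delta\ge0$ and the second one if $\delta<0$, we see that this expression is at most
\begin{align*}
  -\min\{P,P'\}(r'-r)l\le-3(\sqrt{r'}-\sqrt r)^2.
\end{align*}
Furthermore, $q-\bar q=\sqrt{P'}(\sqrt{r'}-\sqrt r)+\bar q(\sqrt r-1)$. Outside $\cB$, it holds that $|w|\le C|y|$ and $|\sqrt r-1|\le C(|y|+|y_*|)$. Hence
\begin{align*}
  J\le-c(q-\bar q)^2+C\delta^2(y^2+y_*^2)+C|\delta|(|yy_*|+|y'y_*'|).
\end{align*}
We apply \eqref{2.H1} with $\phi=y^21_{S^c}$ and \eqref{2.H2} with $\phi=y$:
\begin{align}\label{2.good}
  \avv{J1_{\cB^c}}\le-c\avv{(q-\bar q)^21_{\cB^c}}+C\lambda^2E^{3/4}+C\lambda E.
\end{align}
By Young's inequality, $\lambda^2E^{3/4}\le\lambda(E+\lambda^4)$.

{\em Step 2: Collisions in $\cB$.} From \eqref{2.pp} and $|\psi|\le1/10$, we obtain
\begin{align*}
  |p'-p||\psi|\beta'(z)\le\tfrac35q^2+6\psi^2z_*.
\end{align*}
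The same bound holds at the other three velocities, with $z_*$ replaced by the value of $z$ at the respective collision partner. The first term in $J$ is at most $-4q^2$, and $\beta(z)/Z$ is bounded. Thus, by symmetry,
\begin{align*}
  \avv{J1_\cB}\le-\avv{q^21_\cB}+24\avv{\psi^2z_*1_\cB}+C\avv{|\delta|1_\cB}.
\end{align*}
Inequality \eqref{2.H1} with $\phi=1_S$ gives $\avv{(\psi^2+|\delta|)1_\cB}\le C\lambda m^{3/4}$. This controls the last term and the part of the middle term where $z_*\le2$. For the remaining part, we use $B\le C(1+|v|)(1+|v_*|)$ and \eqref{2.young} with $a=1+|v|$:
\begin{align*}
  \avv{\psi^2z_*1_S(v_*)}&\le C\lambda\av{(1+|v|)z1_S}\\
  &\le C\lambda\big(\av{h(z|Z)}+\av{e^{|v|}1_S}\big)\le C\lambda(E+m^{3/4}).
\end{align*}
Since $(q-\bar q)^2\le2q^2+2|\delta|$, we conclude that
\begin{align*}
  \avv{J1_\cB}\le-\tfrac12\avv{(q-\bar q)^21_\cB}+C\lambda(E+m^{3/4}).
\end{align*}
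Adding \eqref{2.good} proves the lemma.
\end{proof}

The next lemma controls $m^{3/4}$. Its first inequality is a relative version of the relaxation estimate for $\sqrt z$ in \cite{GoSa09}.

\begin{lemma}\label{lem.relax}
Let $|\psi|\le1/10$ and $\psi=O(\eps)$. Then, for every $\alpha>0$,
\begin{align}
  \|y^\perp\|&\le C(\cD^{1/2}+\eps E^{1/2}+E),\label{2.relax}\\
  m^{3/4}&\le\alpha\eps^{-2}\cD+C(\alpha)(E+\eps^6).\label{2.m}
\end{align}
\end{lemma}

\begin{proof}
Inserting $\sqrt z=\sqrt Z+y$, we find that
\begin{align*}
  \sqrt p=\sqrt P+y+y_*+X,\quad X=y(\sqrt{Z_*}-1)+y_*(\sqrt Z-1)+yy_*.
\end{align*}
Therefore $[y]=q-\bar q-(X'-X)$. The measure $\mu_0$ has the same symmetries as $\mu$, and it is dominated by both $C\mu$ and $MM_*d\sigma dv_*dv$. Thus, \eqref{2.gap} yields
\begin{align*}
  \|y^\perp\|\le C\big(\cD^{1/2}+\|\sqrt Z-1\|\,\|y\|+\|y\|^2\big),
\end{align*}
which implies \eqref{2.relax}.

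On $S$, one of $|y^\perp|$ and $|\Pi y|$ is at least $1/6$. Since $\ker L$ is a finite-dimensional space of polynomials,
\begin{align*}
  m\le C\|y^\perp\|^2+C\av{|\Pi y|^4}\le C\|y^\perp\|^2+C\|y\|^4\le C(\cD+\eps^2E+E^2).
\end{align*}
If $E\ge1$, then \eqref{2.m} follows from $m\le1$. If $E\le1$, then
\begin{align*}
  m^{3/4}\le C\eps^{3/2}\big((\eps^{-2}\cD)^{3/4}+E^{3/4}\big)+CE,
\end{align*}
and we apply Young's inequality with exponents $4$ and $4/3$.
\end{proof}

\subsection{Stability estimate}

The structure of the limit system plays no role in this subsection. Let $k:[0,T)\to[0,1]$ be integrable, and let $\psi$ be an admissible function with the following properties:
\begin{itemize}
\item[(B1)] Closeness to local equilibrium: $\psi=O(\eps k(t))$ and $[\psi]=O(\eps^2k(t))$.
\item[(B2)] Consistency: $R=O(\eps k(t))$ and $\Pi R=O(\eps^2k(t))$.
\end{itemize}

\begin{theorem}[Stability around a general approximate solution]\label{thm.4}
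Assume (A1)--(A2) and (B1)--(B2). Then every renormalized solution satisfies
\begin{align*}
  \sup_{0\le t<T}\int_{\T^3}E(t)dx+\eps^{-2}\int_0^T\int_{\T^3}\cD\,dxdt
  \le C\Big(\int_{\T^3}E(0)dx+\eps^4\Big),
\end{align*}
where $C$ depends only on $B$, on the majorants in (B1)--(B2), and on an upper bound for $\int_0^Tk\,dt$.
\end{theorem}

\begin{proof}
We estimate the integrand in \eqref{2.evol}. Lemma \ref{lem.coll} with $\lambda=\eps^2k$ and inequality \eqref{2.m} with a small $\alpha$ give
\begin{align}\label{2.J}
  \frac{\avv{J}}{4\eps^2}\le-c\eps^{-2}\cD+Ck(E+\eps^6).
\end{align}

For the residual term, we write $\beta(z)-Z=2y+Y$. Outside $S$, the function $y$ is bounded and $Y=y^2+2(\sqrt Z-1)y$. On $S$, we have $|Y|\le C|y|$. For $\omega=O(1)$, H\"older's inequality and $m\le CE$ therefore show that
\begin{align*}
  \av{|\omega Y|}\le C(E^{3/4}+\eps E^{1/2}+E^{1/2}m^{1/4})\le C(E^{3/4}+\eps E^{1/2}).
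\end{align*}
By (B2), \eqref{2.relax}, and Young's inequality,
\begin{align*}
  |\av{(\beta(z)-Z)R}|&\le2\|y\|\,\|\Pi R\|+2\|y^\perp\|\,\|R\|+\av{|YR|}\\
  &\le Ck(\eps\cD^{1/2}+\eps^2E^{1/2}+\eps E+\eps E^{3/4})\\
  &\le\alpha\eps^{-2}\cD+C(\alpha)k(E+\eps^4).
\end{align*}
Choosing $\alpha$ small and adding \eqref{2.J}, we arrive at
\begin{align}\label{2.point}
  \frac{\avv{J}}{4\eps^2}-\av{(\beta(z)-Z)R}\le-c\eps^{-2}\cD+Ck(E+\eps^4).
\end{align}
The function $t\mapsto\int_{\T^3}E(t)dx$ is bounded by \eqref{1.ei}. We insert \eqref{2.point} into \eqref{2.evol} and apply Gronwall's lemma.
\end{proof}

\subsection{Construction of the approximate solution}

Let $W$ be a strong solution to \eqref{1.avg}, and set $k(t)=\|W(t)\|_{H^{12}}/(1+K)$. Then $k\le1$ and $\int_0^Tk\,dt\le1$. In this subsection, all constants and majorants depend only on $B$ and $K$. We first remove the nonresonant oscillations.

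\begin{lemma}\label{lem.corr}
There exist smooth functions $g_1$ and $f$ with values in $\ker L$ such that $g=V_\eps+\eps g_1$ satisfies
\begin{align}\label{2.g}
  \pa_tg+\eps^{-1}\cA g=\cG(g)+\eps f,\quad \|g_1(t)\|_{H^8}+\|f(t)\|_{H^6}\le Ck(t).
\end{align}
\end{lemma}

\begin{proof}
The group $e^{s\cA}$ is unitary on every space $H^j(\T^3;\ker L)$. On the Fourier mode $n\in{\mathbb Z}^3$, its frequencies are $0$ and $\pm2\pi c_0|n|$, where $c_0=\sqrt{5/3}$. Hence, the interaction of the modes $n$ and $n'$ in $\cG_s(W)$ oscillates in $s$ with frequencies $2\pi c_0\xi$, where
\begin{align*}
  \xi=\pm a_1\pm a_2\pm a_3,\quad a_1\in\{0,|n|\},\ a_2\in\{0,|n'|\},\ a_3\in\{0,|n+n'|\}.
\end{align*}
The linear part of $\cG_s$ has frequencies of the same form with $n'=0$. The terms with $\xi=0$ make up $\overline\cG(W)$.

We claim that $|\xi|\ge c(1+|n|+|n'|)^{-3}$ whenever $\xi\ne0$. The product of the four numbers $a_1\pm a_2\pm a_3$ is a polynomial in $a_1^2,a_2^2,a_3^2$ with integer coefficients, so it is an integer. If it is nonzero, the claim follows. Otherwise, one of the four numbers vanishes. Up to an overall sign, $\xi$ differs from this number in exactly one sign. Thus $|\xi|=2a_i\ge2$ for some $i$, and the claim is proved.

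Now define
\begin{align*}
  W_1(t,s)=\int_0^s\big(\cG_{s'}(W(t))-\overline\cG(W(t))\big)ds'.
\end{align*}
This is the sum of a linear and a bilinear Fourier multiplier applied to $W(t)$. By the claim, their symbols are bounded, uniformly in $s$, by $C(1+|n|)^2$ and $C(1+|n|+|n'|)^4$, respectively. Equation \eqref{1.avg} gives $\|\pa_tW\|_{H^{10}}\le Ck$. Consequently,
\begin{align*}
  \|W_1(t,s)\|_{H^8}+\|\pa_tW_1(t,s)\|_{H^6}\le Ck(t).
\end{align*}
With $g_1(t)=e^{-t\cA/\eps}W_1(t,t/\eps)$, we compute
\begin{align*}
  \pa_tg+\eps^{-1}\cA g=\cG(V_\eps)+\eps e^{-t\cA/\eps}(\pa_tW_1)(t,t/\eps).
\end{align*}
Since $\|\cG(g)-\cG(V_\eps)\|_{H^6}\le C\eps k$, this proves \eqref{2.g}.
\end{proof}

In the rest of this subsection, $(\rho,u,\theta)$ denotes the components of $g$. We have
\begin{align*}
  v\cdot\na_xg=\cA g+\sA:\na u+\sB\cdot\na\theta.
\end{align*}
We define the Chapman--Enskog corrector and the truncated expansion by
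\begin{align}\label{2.psi}
  \varphi=-\widehat\sA:\na u-\widehat\sB\cdot\na\theta,\quad
  \psi=(\eps g+\eps^2\varphi)1_{\{\omega_0(v)\le\eps^{-1/2}\}},
\end{align}
where $\omega_0=1+|v|^2+|\widehat\sA|+|\widehat\sB|$. Then $\Pi\varphi=0$ and $L\varphi=-(v\cdot\na_xg)^\perp$.

\begin{lemma}\label{lem.cons}
For sufficiently small $\eps$, the function $\psi$ is admissible and satisfies (B1)--(B2).
\end{lemma}

\begin{proof}
By \eqref{2.g} and Sobolev embedding, the components of $g$, $\na_xg$, $\na_x^2g$, $\eps\pa_tg$, $\eps\pa_t\na_xg$, and $f$ are bounded by $Ck$. Thus $|\psi|\le C\eps^{1/2}$, and $\psi$ is admissible for small $\eps$. Lemma \ref{lem.L} shows that $\omega_0=O(1)$, so that
\begin{align*}
  1_{\{\omega_0>\eps^{-1/2}\}}\le(\eps\omega_0^2)^j=O(\eps^j)\quad\mbox{for every }j\ge1.
\end{align*}
The cutoff in \eqref{2.psi} therefore changes $\psi$ and $\cT\psi$ only by $O(\eps^4k)$. As $[g]=0$, we obtain $[\psi]=\eps^2[\varphi]+O(\eps^4k)$, and (B1) follows.

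Since $\psi$ is bounded, Taylor's formula gives $Z_*=1+\eps g_*+O(\eps^2k)$ and $e^{[\psi]}-1=\eps^2[\varphi]+O(\eps^4k)$. Hence
\begin{align*}
  \frac{\cQ(Z)}{\eps^2Z}=\frac1{\eps^2}\iint Z_*(e^{[\psi]}-1)BM_*d\sigma dv_*
  =-L\varphi+\eps N+O(\eps^2k),
\end{align*}
where $N=\iint g_*[\varphi]BM_*d\sigma dv_*$. Using $v\cdot\na_xg+L\varphi=\cA g$ and \eqref{2.g}, we find that
\begin{align}\label{2.R}
  R=\eps\big(\cG(g)+v\cdot\na_x\varphi-N+\eps\pa_t\varphi\big)+O(\eps^2k).
\end{align}
In particular, $R=O(\eps k)$. It remains to show that $\Pi$ annihilates the expression in parentheses.

Let $\chi\in\ker L$. The product $(\chi+\chi_*)(g+g_*)$ is unchanged by a collision, whereas $[\varphi]$ changes its sign. Therefore
\begin{align*}
  \avv{\chi(g+g_*)[\varphi]}=\tfrac12\avv{(\chi+\chi_*)(g+g_*)[\varphi]}=0,
\end{align*}
and we infer that
\begin{align*}
  \av{\chi N}=-\avv{\chi g[\varphi]}=\av{\chi gL\varphi}
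  =-\av{\chi g(\sA:\na u+\sB\cdot\na\theta)}.
\end{align*}
The components of $\Pi\phi$ are $\av{\phi}$, $\av{v\phi}$, and $\av{(\frac13|v|^2-1)\phi}$. Moreover,
\begin{align*}
  \av{\sA_{ij}\sA_{kl}}=\delta_{ik}\delta_{jl}+\delta_{il}\delta_{jk}-\tfrac23\delta_{ij}\delta_{kl},
  \quad\av{\sB_i\sB_j}=\tfrac52\delta_{ij}.
\end{align*}
Since $L$ commutes with orthogonal transformations, we also have $\av{\sA_{ij}\widehat\sA_{kl}}=\nu\av{\sA_{ij}\sA_{kl}}$ and $\av{\sB_i\widehat\sB_j}=\kappa\av{\sB_i\sB_j}$, and the mixed moments vanish by parity. These identities yield
\begin{align*}
  -\Pi N&=\big(0,\ \Sigma(u)u+\tfrac52\theta\na\theta,\ \tfrac53u\cdot\na\theta\big),\\
  \Pi(v\cdot\na_x\varphi)&=-\big(0,\ \nu\diver\Sigma(u),\ \tfrac53\kappa\Delta\theta\big).
\end{align*}
The sum of the right-hand sides is $-\cG(g)$. Together with $\Pi\pa_t\varphi=0$ and \eqref{2.R}, this shows that $\Pi R=O(\eps^2k)$.
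\end{proof}

\subsection{Convergence proof}\label{sec.end}

\begin{proof}[Proof of Theorem \ref{thm.2}]
Let $\psi$ be given by \eqref{2.psi}. The function $a=\eps V_\eps-\psi$ satisfies $a=O(\eps^2)$ and $|a|\le C(1+\eps|v|^2)$. For small $\eps$, it follows that
\begin{align*}
  \av{(Z+e^{\eps V_\eps})(\cosh a-1)}\le C\av{a^2e^{C\eps|v|^2}}\le C\eps^4.
\end{align*}
We apply \eqref{2.change} in both directions and use \eqref{2.equiv}:
\begin{align}\label{2.comp}
  H(F_\eps|M_\eps)\le4\int_{\T^3}Edx+C\eps^4,\quad
  \int_{\T^3}Edx\le4H(F_\eps|M_\eps)+C\eps^4.
\end{align}
Estimate \eqref{1.main} now follows from Theorem \ref{thm.4} and Lemma \ref{lem.cons}.

Next, we use \eqref{2.young} with $Z$ replaced by $e^{\eps V_\eps}$ and $a=\pm\eps^2(1+|v|^2)$, where the sign is that of $F_\eps-M_\eps$:
\begin{align*}
  \eps^2\int_{\T^3}\int_{\R^3}(1+|v|^2)|F_\eps-M_\eps|dvdx\le H(F_\eps|M_\eps)+C\eps^4.
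\end{align*}
The function $M_\eps-M(1+\eps V_\eps)$ is of order $\eps^2$ in the same weighted norm. This proves \eqref{1.L1}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.1}]
The function $W=(-\theta,u,\theta)$ satisfies $\cA W=0$. Hence $\overline\cG(W)$ is the orthogonal projection of $\cG(W)$ onto $\ker\cA$. On the velocity component, this is the Leray projection. A pair $(\tilde\rho,\tilde\theta)$ of scalar components with zero mean is mapped to $\frac15(3\tilde\theta-2\tilde\rho)(-1,1)$. The scalar components of $\cG(W)$ have zero mean, and $\Sigma(u)u=u\cdot\na u+\frac12\na|u|^2$, because $\diver u=0$. Thus, \eqref{1.avg} reduces to \eqref{1.nsf}. As $V_\eps=W=V$, Theorem \ref{thm.2} gives \eqref{1.main} and \eqref{1.L1}.

To prove \eqref{1.opt}, set $y_0=\sqrt z-e^{\eps V/2}$. Taylor's formula shows that
\begin{align*}
  \big\|y_0-y-\tfrac12\eps^2(g_1+\varphi)\big\|\le C\eps^3.
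\end{align*}
Since $g_1\in\ker L$ and $\varphi=-\widehat\sA:\na u-\widehat\sB\cdot\na\theta+O(\eps)$, where $(u,\theta)$ is the solution to \eqref{1.nsf}, we have
\begin{align*}
  \|y_0\|\ge\|y_0^\perp\|\ge\tfrac12\eps^2\|\widehat\sA:\na u+\widehat\sB\cdot\na\theta\|-\|y^\perp\|-C\eps^3.
\end{align*}
Theorem \ref{thm.4} gives $\int_{\T^3}Edx\le C\eps^4$ and $\int_0^T\int_{\T^3}\cD\,dxdt\le C\eps^6$. By \eqref{2.relax}, the integral of $\|y^\perp\|$ over $(0,T')\times\T^3$ is at most $C(T')\eps^3$. Therefore,
\begin{align*}
  \liminf_{\eps\to0}\frac1{\eps^2}\int_0^{T'}\int_{\T^3}\|y_0\|dxdt
  \ge\frac12\int_0^{T'}\int_{\T^3}\|\widehat\sA:\na u+\widehat\sB\cdot\na\theta\|dxdt.
\end{align*}
The right-hand side vanishes only if $\Sigma(u)=0$ and $\na\theta=0$, which on the torus forces $u$ and $\theta$ to be constant in $x$. We conclude with the Cauchy--Schwarz inequality and $\int_{\T^3}\|y_0\|^2dx\le H(F_\eps|M_\eps)$.
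\end{proof}

\section{Proof of Theorem \ref{thm.3}}\label{sec.3}

We add to $\psi$ a term that relaxes on the time scale $\eps^2$. In this section, $\|\cdot\|_{x,v}$ is the norm of $L^2(Mdvdx)$, and $\delta\in(0,1)$ is a parameter. Constants $C$ are independent of $\delta$, while $C_\delta$ and the majorants in the $O$ notation may depend on it.

\subsection{Construction of the initial layer}

\begin{lemma}\label{lem.layer}
There exists $\ell\in C_c^\infty([0,\infty)\times\T^3\times\R^3)$ such that
\begin{align*}
  \|\ell(0)-(g^0)^\perp\|_{x,v}\le\delta,\quad
  \int_0^\infty\|(\pa_s+L)\ell\|_{x,v}ds\le\delta,\quad
  \sup_{s\ge0}\|\ell(s)\|_{x,v}\le\|g^0\|_{x,v}+2.
\end{align*}
\end{lemma}

\begin{proof}
The operator $L$ is self-adjoint and nonnegative on $L^2(Mdvdx)$, with domain $\operatorname{dom}L=L^2(\Lambda^2Mdvdx)$ \cite{Gra63}. It has a spectral gap by \eqref{2.gap}. Choose $\ell_0\in\operatorname{dom}L$ with $\Pi\ell_0=0$ and $\|\ell_0-(g^0)^\perp\|_{x,v}\le\delta/2$.

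The function $e^{-sL}\ell_0$ decays exponentially. After multiplication by a smooth cutoff at a large time, it satisfies the first two inequalities with $\delta/2$. The product belongs to $H^1(0,\infty;L^2(Mdvdx))\cap L^2(0,\infty;\operatorname{dom}L)$. Smooth compactly supported functions are dense in this space, and the approximations can be supported in a fixed time interval. A sufficiently good approximation satisfies the first two inequalities. The third one follows from them by Duhamel's formula, since $e^{-sL}$ is a contraction.
\end{proof}

\subsection{Convergence proof}

Let $\ell(s)=0$ for $s\ge s_\delta$, and set
\begin{align*}
  \tilde\psi(t)=\psi(t)+\eps\ell(t/\eps^2),
\end{align*}
where $\psi$ is given by \eqref{2.psi}. For small $\eps$, this function is admissible. From now on, $Z$, $E$, $J$, and $R$ refer to $\tilde\psi$. We estimate the terms in \eqref{2.evol}.

{\em Step 1: Initial value.} Let $z^0=F_\eps^0/M$. The functions $(\beta(z^0)-1)/\eps$ are bounded in $L^2(Mdvdx)$ by \eqref{2.equiv} with $\psi=0$. Since $0\le z^0-\beta(z^0)\le2h(z^0|1)$, they differ from $(z^0-1)/\eps$ by at most $C\eps$ in $L^1(Mdvdx)$. Hence, they converge to $g^0$ weakly in $L^2(Mdvdx)$. Moreover, $\tilde\psi(0)/\eps\to\Pi g^0+\ell(0)$ strongly in this space. We write
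\begin{align*}
  \eta=h(z|1)-\tilde\psi(\beta(z)-1)+e^{\tilde\psi}-1-\tilde\psi
\end{align*}
and use (A3) to obtain
\begin{align}\label{3.init}
  \lim_{\eps\to0}\frac1{\eps^2}\int_{\T^3}E(0)dx=\frac12\|(g^0)^\perp-\ell(0)\|_{x,v}^2\le\delta.
\end{align}

{\em Step 2: The interval $[0,s_\delta\eps^2]$.} By \eqref{1.ei}, Lemma \ref{lem.eta}, and Lemma \ref{lem.layer},
\begin{align}\label{3.apriori}
  \int_{\T^3}E(t)dx\le C\big(H(F_\eps^0|M)+\|\tilde\psi(t)\|_{x,v}^2\big)\le C\eps^2.
\end{align}
As $\tilde\psi=O(\eps)$, Lemma \ref{lem.coll} applies with $\lambda=\eps$. Using $m\le CE$, Jensen's inequality in $x$, and \eqref{3.apriori}, we find that
\begin{align*}
  \int_0^{s_\delta\eps^2}\int_{\T^3}\frac{\avv{J}}{4\eps^2}dxdt
  \le C_\delta\eps(\eps^2+\eps^{3/2}+\eps^4)\le C_\delta\eps^{5/2}.
\end{align*}
Furthermore, $\cT\tilde\psi=\eps^{-1}\pa_s\ell+O(1)$ and $[\tilde\psi]=\eps[\ell]+O(\eps^2)$. Expanding $\cQ(Z)/Z$ as in Lemma \ref{lem.cons}, we get
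\begin{align*}
  R=\eps^{-1}\big((\pa_s+L)\ell\big)(t/\eps^2)+O(1).
\end{align*}
It follows from \eqref{2.equiv} and \eqref{3.apriori} that
\begin{align*}
  \int_0^{s_\delta\eps^2}\int_{\T^3}|\av{(\beta(z)-Z)R}|dxdt
  \le C\eps\int_0^{s_\delta\eps^2}\|R\|_{x,v}dt\le C\delta\eps^2+C_\delta\eps^3.
\end{align*}

{\em Step 3: Later times.} For $t\ge s_\delta\eps^2$, we have $\tilde\psi=\psi$. Thus, the pointwise bound \eqref{2.point} holds with constants independent of $\delta$. We insert it, together with \eqref{3.init} and Step 2, into \eqref{2.evol}. For small $\eps$ and $s_\delta\eps^2\le t<T$, this gives
\begin{align*}
  \int_{\T^3}E(t)dx\le C\delta\eps^2+C_\delta\eps^{5/2}
  +C\int_{s_\delta\eps^2}^tk(s)\int_{\T^3}E(s)dxds.
\end{align*}
Gronwall's lemma and \eqref{2.comp} yield
\begin{align*}
  \limsup_{\eps\to0}\sup_{\tau\le t<T}\eps^{-2}H(F_\eps(t)|M_\eps(t))\le C\delta.
\end{align*}
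Since $\delta$ is arbitrary, the theorem is proved.\qed

\section{Examples}\label{sec.ex}

Sections \ref{sec.flow} and \ref{sec.sound} give fluid solutions of arbitrary size for which the estimates hold with $T=\infty$. Section \ref{sec.rough} illustrates the class of kinetic data.

\subsection{Planar and Beltrami flows}\label{sec.flow}

Let $u^0$ and $\theta^0$ be smooth with zero mean, and let $\diver u^0=0$. Suppose that $u^0$ is a planar field depending only on $(x_1,x_2)$, or an eigenfield of the curl operator. In both cases, the solution to \eqref{1.nsf} is global and decays exponentially in every Sobolev space. Theorem \ref{thm.1} therefore applies with $T=\infty$. The kinetic solution does not need to share any symmetry of the flow.

\subsection{Nonlinear sound waves}\label{sec.sound}

Let $c_0=\sqrt{5/3}$ and $V_+=(1,c_0e_1,\frac23)$, and consider $W=w(t,x_1)V_+$, where $w$ has zero mean. Then $\cA W=c_0\pa_1W$, so the acoustic group acts on $W$ by translation. The function $\cG(W)$ has zero mean, and only its component along $V_+$ is resonant. We compute $\|V_+\|^2=\frac{10}3$ and
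\begin{align*}
  \av{V_+\cG(W)}=\tfrac{10}9(2\nu+\kappa)\pa_1^2w-\tfrac{40}9c_0w\pa_1w.
\end{align*}
Hence, \eqref{1.avg} becomes the viscous Burgers equation
\begin{align*}
  \pa_tw+\tfrac43c_0w\pa_1w=\tfrac13(2\nu+\kappa)\pa_1^2w.
\end{align*}
Its smooth solutions with zero mean are global and decay exponentially. If $H(F_\eps^0|M_\eps(0))\le C_0\eps^4$, Theorem \ref{thm.2} shows that every renormalized solution satisfies
\begin{align*}
  \sup_{t\ge0}\Big\|\frac{F_\eps(t)-M}{\eps}-w\Big(t,x_1-\frac{c_0t}{\eps}\Big)MV_+\Big\|_{L^1(\T^3\times\R^3)}\le C\eps.
\end{align*}

\subsection{Data with vacuum or concentrations}\label{sec.rough}

Let $\Omega_\eps\subset\T^3$ have measure at most $\eps^4$, let $G\ge0$ be any fixed density with $H(G|M)<\infty$, and set
\begin{align*}
  F_\eps^0=M_\eps(0)1_{\T^3\setminus\Omega_\eps}+\eps^4G.
\end{align*}
By the convexity of the relative entropy, $H(F_\eps^0|M_\eps(0))\le C\eps^4$. These data may vanish on open sets and need not belong to any space $L^p$ with $p>1$, so the perturbative theories do not cover them. Theorems \ref{thm.1} and \ref{thm.2} still give the rate $O(\eps)$. In particular, any two renormalized solutions starting from $F_\eps^0$ stay within distance $C\eps^2$ of each other in $L^1(\T^3\times\R^3)$ for $0\le t<T$.

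\end{document}
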